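\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\newcommand{\E}{\mathbb E}
\newcommand{\ED}{\mathbb E^{\Delta}}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\Hb}{\mathbf H}
\newcommand{\hG}{\widehat G}
\newcommand{\hV}{\widehat V}
\newcommand{\hW}{\widehat W}
\newcommand{\hX}{\widehat X}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\fr}{\mathrm{sc}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Im}{\operatorname{Im}}
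\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Bulk universality for random Hamiltonians with local interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a quantum system on a finite connected graph, with a $q$-dimensional spin at each site and with independent GUE matrices as nearest neighbour couplings and on-site fields. We prove that, as $q\to\infty$, the local eigenvalue statistics at every bulk energy are given by the sine kernel. The graph is arbitrary, so the number of random variables may be an arbitrarily small power of the number of eigenvalues. The result follows from a local law on the optimal scale and a universality theorem for Kronecker matrices $K_0\otimes I+\sum_iK_i\otimes X_i$ in which the dimension of the coefficients is any power of the dimension of the GUE matrices $X_i$. These hold under two conditions on the Dyson equation, which we verify for local Hamiltonians in the whole bulk.
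\end{abstract}

\section{Introduction}

Random matrices entered physics through Wigner's hypothesis that the energy levels of a complicated quantum system are locally distributed like the eigenvalues of a large Gaussian matrix. For matrices with independent entries this is now a theorem, see \cite{EY}, and it has been extended to correlated matrices \cite{AEK,EKS} and to band matrices \cite{YY}. The Hamiltonian of a many-body system looks quite different. It is a sum of terms that act on a few particles each, and it has far fewer parameters than eigenvalues. Random ensembles with this structure go back to French and Wong \cite{FW}. For spin systems their density of states was found in \cite{KLW,ES}, and Wigner--Dyson statistics were observed numerically in \cite{KLW}. When the interaction graph is fixed and the dimension of the spins grows, the global law was proved in \cite{CC} and strong convergence in \cite{CY,CGV}. These theorems concern scales far above the level spacing.

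Tensor structures also arise for polynomials of random matrices, whose linearizations are Kronecker matrices $K_0\otimes I+\sum_iK_i\otimes X_i$ \cite{AEKN}. Here the $K_i$ are deterministic of size $m$ and the $X_i$ are random of size $N$. Erd\H{o}s, Kr\"uger and Nemish \cite{EKN} proved the optimal local law for polynomials under a boundedness and a stability condition on the Dyson equation. They left universality open and identified the obstacle: a Kronecker matrix has no GUE component on which Dyson Brownian motion could run. Guionnet, Huang and Wang \cite{GHW} recently proved bulk universality for noncomposite polynomials outside finitely many energies, using the characterization of the sine process by loop equations \cite{BH}. In both works $m$ is fixed, so a matrix of size $n=mN$ still contains of order $n^2$ independent variables.

In this paper we overcome the same obstacle when $m$ is an arbitrary power of $N$. This is the regime of many-body systems, because a local Hamiltonian is a Kronecker matrix with respect to any one of its sites. We obtain the sine kernel for nearest neighbour Hamiltonians on every connected graph, in particular on chains of any length and on boxes in $\mathbb Z^d$, in the limit of large spin dimension. On $s$ sites such a Hamiltonian contains only $O(n^{4/s})$ random variables.

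Let us describe the proof. The usual fluctuation estimates for the resolvent lose powers of $m$, and in our regime they stop far above the level spacing. We therefore reveal the Gaussian part $W$ of the matrix in finitely many portions of decreasing variance. Before a portion of variance $t$ is added, we view $W$ through a spectral window of width about $t$ of the matrix built so far, and we measure how far its covariance is from that of a GUE matrix. The main result of the analysis is that this distance, once it is a small power of $n$, stays small under the passage to the next scale. After a bounded number of steps the window contains so few eigenvalues that the last portion can be replaced by a true GUE matrix. Then the theorem of Landon, Sosoe and Yau \cite{LSY} applies.

There are three difficulties. First, $W$ moves the whole window by much more than its width, so we work in a randomly moving frame. Second, the evolution of each error term involves longer error terms. We close this hierarchy by showing that all sufficiently long terms are small for algebraic reasons. Third, the induction must be started. For this we prove that observables thermalize at a polynomial rate in the limit $N\to\infty$, and we return to finite $N$ by the polynomial method of \cite{CGTV,CGV}. Following products of resolvents along characteristics is an established technique \cite{vSW,CEH,YY}, and the gain from centring an observable is that of \cite{CES}. The use of irreducibility to control the stability operator appears for fixed $m$ in \cite{GHW}; we need a version that is uniform in $m$.

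Our theorems concern complex Gaussian couplings. The local law is optimal in its scale but not in its error term. The limit of a growing graph at fixed spin dimension remains open.

The results are stated in Section~\ref{sec:main}. Section~\ref{sec:dyson} contains the estimates on the initial scale. The induction is set up in Section~\ref{sec:frames} and carried out in Section~\ref{sec:descent}. The local law and universality are proved in Section~\ref{sec:univ}, and local Hamiltonians are treated in Section~\ref{sec:local}.

\section{Main results}\label{sec:main}

We write $\la\cdot\ra$ for the normalized trace, $\|\cdot\|$ for the operator norm and $\|\cdot\|_p$ for the unnormalized norm of the Schatten class $S_p$. GUE matrices are normalized by $\E X^2=I$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-D})$ for every $D$.

Given a random matrix with eigenvalues $\lambda_1,\dots,\lambda_n$, a density $\rho$ and $O\in C_c(\RR^k)$, put
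\begin{align*}
\mathcal C(O,E)&:=\E\sum_{i_1,\dots,i_k\text{ distinct}}O\big(n\rho(E)(\lambda_{i_1}-E),\dots,n\rho(E)(\lambda_{i_k}-E)\big),\\
\mathcal C_{\sin}(O)&:=\int_{\RR^k}O(x)\det\Big(\frac{\sin\pi(x_i-x_j)}{\pi(x_i-x_j)}\Big)_{i,j=1}^k\,dx .
\end{align*}

\subsection{Local Hamiltonians}

Fix a finite set $\mathcal V$ of \emph{sites}, a family $\mathcal E$ of nonempty subsets of $\mathcal V$, called \emph{terms}, and constants $a_e>0$, $e\in\mathcal E$. On the space $(\CC^q)^{\otimes\mathcal V}$ of dimension $n=q^{|\mathcal V|}$ consider
\begin{equation}\label{eq:local}
\Hb=\sum_{e\in\mathcal E}a_e\,X_e\otimes I_{\mathcal V\setminus e},
\end{equation}
where the $X_e$ are independent GUE matrices acting on $(\CC^q)^{\otimes e}$.

\begin{ass}\leavevmode
\begin{itemize}
\item[(\textbf{H1})] The hypergraph $(\mathcal V,\mathcal E)$ is connected.
\item[(\textbf{H2})] There are a term $e_0$ with $|e_0|\le|\mathcal V|/2$ and a site $v\in e_0$ such that no other term meets $e_0\setminus\{v\}$.
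\end{itemize}
\end{ass}

If there are at least two sites, (\textbf{H2}) holds as soon as one site carries a field, $e_0=\{v\}$. It holds without any field for nearest neighbour interactions on an open chain, or on any tree, with at least four sites.

\begin{thm}[Universality for local Hamiltonians]\label{thm:local}
Assume \textup{(\textbf{H1})--(\textbf{H2})} and let $q\to\infty$. The limiting eigenvalue distribution of \eqref{eq:local} has a continuous density $\rho$. For every $E$ with $\rho(E)>0$, every $k$ and every $O\in C_c(\RR^k)$,
\[
\mathcal C(O,E)\longrightarrow\mathcal C_{\sin}(O).
\]
\end{thm}

\subsection{Kronecker matrices and the Dyson equation}

Let $K_0,\dots,K_d\in\CC^{m\times m}$ be Hermitian and let $X_1,\dots,X_d$ be independent $N\times N$ GUE matrices. We identify $B\in\CC^{m\times m}$ with $B\otimes I_N$ and set
\begin{equation}\label{eq:kron}
\Hb=K_0+W,\qquad W=\sum_{i=1}^dK_i\otimes X_i,\qquad \Gamma[B]=\sum_{i=1}^dK_iBK_i,\qquad n=mN.
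\end{equation}
All of $m$, $d$ and $K_i$ may depend on $N$. We only require, for some constant $C_0$,
\begin{equation}\label{eq:size}
m\le N^{C_0},\qquad \|K_0\|+\|\Gamma[I]\|\le C_0 .
\end{equation}
For $\Im z>0$ the Dyson equation
\begin{equation}\label{eq:MDE}
-M^{-1}=z-K_0+\Gamma[M]
\end{equation}
has a unique solution $M=M(z)$ with $\Im M>0$ \cite{HRS}. Fix a compact interval $\mathcal I$.

\begin{ass} For $\Re z\in\mathcal I$ and $0<\Im z\le1$:
\begin{itemize}
\item[(\textbf{M1})] $\|M\|\le C_0$ and $\Im M\ge C_0^{-1}$.
\item[(\textbf{M2})] $\|B\|_2\le C_0\|B-\Gamma[MBM]\|_2$ for all $B\in\CC^{m\times m}$. Moreover, for real $z\in\mathcal I$ and $\la B\Im M\ra=0$ the same inequality holds with $MBM$ replaced by $M^*BM$ or by $MBM^*$.
\end{itemize}
\end{ass}

The first part of (\textbf{M2}) bounds $\partial_zM$. Hence $M$ extends continuously to $\mathcal I$, and the second part refers to this extension. The density of states is $\rho(E):=\pi^{-1}\la\Im M(E)\ra$. These conditions are modelled on those of \cite{EKN}. The lower bound on $\Im M$ and the second part of (\textbf{M2}) are added to exclude direct sums, for which universality fails.

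\begin{thm}[Local law and universality for Kronecker matrices]\label{thm:kron}
Assume \eqref{eq:size} and \textup{(\textbf{M1})--(\textbf{M2})}. Let $\mathcal I'$ be a compact interval in the interior of $\mathcal I$, and let $N\to\infty$.
\begin{itemize}
\item[(i)] For every $\gamma>0$ there is $c>0$ such that w.o.p., for all intervals $\mathcal J\subset\mathcal I'$ with $|\mathcal J|\ge n^{-1+\gamma}$,
\[
\Big|\#\{i:\lambda_i\in\mathcal J\}-n\int_{\mathcal J}\rho\Big|\le n^{1-c}|\mathcal J| .
\]
\item[(ii)] Let $b=n^{-1/2}N^{-1/4}$. For every $k$ and $O\in C_c(\RR^k)$, uniformly in $E_0\in\mathcal I'$,
\[
\frac1{2b}\int_{E_0-b}^{E_0+b}\mathcal C(O,E)\,dE\longrightarrow\mathcal C_{\sin}(O).
\]
\end{itemize}
\end{thm}

For example, let $K_0=0$ and let $K_1,\dots,K_d$ be a quantum expander: $\Gamma[I]=I$ and $\|\Gamma[B]\|_2\le(1-c)\|B\|_2$ for traceless $B$. Then $M$ is the Stieltjes transform of the semicircle law, and (\textbf{M1})--(\textbf{M2}) hold on every compact $\mathcal I\subset(-2,2)$.

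We use the following standard facts without further comment. A centred Gaussian matrix $Y$ of size at most $n^C$ with $\|\E Y^*Y\|+\|\E YY^*\|\le1$ satisfies $\E\|Y\|\le C\sqrt{\log n}$, and $\|Y\|\le\log n$ w.o.p.\ \cite[Theorem 4.1.1]{Tropp}. All moments of the norm of a matrix-valued Gaussian polynomial of bounded degree are comparable \cite[Section 3.2]{LT}. A polynomial of degree $D$ bounded by $1$ on an interval of length $a$ has derivative at most $2D^2/a$ there (Markov's inequality). Finally, our quantities are $n^C$-Lipschitz in their parameters, where large imaginary parts $y$ are parametrized by $1/y$. By a net argument, estimates that hold w.o.p.\ therefore hold simultaneously in these parameters.

\section{The Dyson equation and estimates on the initial scale}\label{sec:dyson}

\subsection{The free model}

Let $l_i$ be the creation operators on the full Fock space, $l_i^*l_j=\delta_{ij}$, with vacuum vector $\Omega$ and vacuum state $\tau$. Put $l=\sum_iK_i\otimes l_i$ and $H_\fr=K_0+l+l^*$. Then $l^*Bl=\Gamma[B]$ and $M(z)=(\mathrm{id}\otimes\tau)(H_\fr-z)^{-1}$, see e.g.\ \cite[Section 4]{EKN}. By \eqref{eq:MDE},
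\begin{equation}\label{eq:factor}
H_\fr-z=(1+l^*M)(M^{-1}+l),
\end{equation}
and the same holds with $\bar z$ and $M^*$. For $a,b\in\{+,-\}$ we write
\[
M_+=M,\quad M_-=M^*,\quad A=\Im M,\quad J=\Im z+\Gamma[A],\quad \cT_{ab}[B]=\Gamma[M_a^*BM_b].
\]
The imaginary part of \eqref{eq:MDE} reads $A=M_a^*JM_a$. Under (\textbf{M1}) the matrices $M$, $A$, $J$ and their inverses are bounded. Hence $|B|^2:=\Tr AB^*J^{-1}B$ defines a Hilbert norm equivalent to $\|B\|_2$. With $B'=J^{-1/2}BJ^{-1/2}$ and $v_a=J^{1/2}M_a\,l\,J^{-1/2}$ we have
\begin{equation}\label{eq:v}
v_a^*v_a=1-(\Im z)J^{-1}\le1,\qquad (\cT_{ab}[B])'=v_a^*B'v_b .
\end{equation}

\begin{lem}\label{lem:contr}
If \textup{(\textbf{M1})} holds at $z$, then for all $B$
\begin{equation}\label{eq:contr}
c\sum_{i=1}^d\big\|J^{-1}BM_bK_i-M_aK_iJ^{-1}\cT_{ab}[B]\big\|_2^2\le(1-c\Im z)|B|^2-|\cT_{ab}[B]|^2 .
\end{equation}
Assume also \textup{(\textbf{M2})}. If $a\ne b$, or if $z$ is real and $\la AB\ra=0$, then $B=(1-\cT_{ab})[B_{ab}]$ for a matrix $B_{ab}$ with $\|B_{ab}\|_2\le C\|B\|_2$ and $\|B_{ab}\|\le C(\log n)\|B\|$.
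\end{lem}

\begin{proof}
Put $D=v_a^*B'v_b$. Since $v_a$ is a contraction,
\[
(B'v_b-v_aD)^*(B'v_b-v_aD)\le v_b^*B'^*B'v_b-D^*D .
\]
Both sides belong to $\CC^{m\times m}$. Taking the trace against $J^{1/2}AJ^{1/2}$ and using $M_b\Gamma[A]M_b^*\le(1-c\Im z)A$ gives \eqref{eq:contr}.

For real $z$ the map $\cT_{aa}$ preserves $\la AB\ra$. Thus in both cases of the second claim, (\textbf{M2}) and the parallelogram law show that $\frac12(1+\cT_{ab})$ contracts $|\cdot|$ by a factor $1-c$ on an invariant subspace containing $B$. By \eqref{eq:v} its powers are also bounded with respect to the operator norm. So the $k$th term of $B_{ab}:=\frac12\sum_{k\ge0}2^{-k}(1+\cT_{ab})^k[B]$ has norm at most $C\min(1,\sqrt m\,e^{-ck})\|B\|$.
\end{proof}

Differentiating \eqref{eq:MDE} gives $\partial_zM=M(1-\cT_{-+})^{-1}[I]M$. Therefore
\begin{equation}\label{eq:lip}
\|\partial_zM\|\le C\log n,\qquad \la(\partial_zM)^*\partial_zM\ra\le C .
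\end{equation}
If $\Gamma$ is replaced by $s\Gamma$, the same bounds hold for $\partial_sM$ as long as (\textbf{M1})--(\textbf{M2}) hold with $2C_0$. A continuity argument shows that these conditions persist for $1-N^{-c}\le s\le1$, and that $M$ changes by $O((1-s)\log n)$.

\begin{lem}[Thermalization in the free model]\label{lem:therm}
Assume \textup{(\textbf{M1})--(\textbf{M2})}. Let $E\in\mathcal I$, $0<\eta\le1$ and $\la B\Im M(E)\ra=0$. Put $G_\pm=(H_\fr-E\mp\ii\eta)^{-1}$ and $Q_\fr=|\eta G_+|^{1/2}$. Then
\[
\|Q_\fr BQ_\fr\|\le C\eta^{1/4}(\log n)\|B\|,\qquad
\|(\mathrm{id}\otimes\tau)[G_a^*BG_b]\|_2\le C(\log n)\|B\|_2 .
\]
\end{lem}

\begin{proof}
For the first bound take $z=E$. Let $f$ be a vector with $\|f\|\le1$ and $\|(H_\fr-E)f\|\le\epsilon$, and put $f_a=J^{-1/2}(M_{-a}^{-1}+l)f$. Then $f_+-f_-=2\ii J^{1/2}f$, and \eqref{eq:factor} gives $(1+v_a^*)f_a=J^{-1/2}(H_\fr-E)f$. Hence
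\[
\|(1+v_a)f_a\|^2\le2\Re\la(1+v_a^*)f_a,f_a\ra\le C\epsilon .
\]
By Lemma~\ref{lem:contr} we have $B'=B_{ab}'-v_a^*B'_{ab}v_b$, so
\[
4|\la f,Bf\ra|\le\sum_{a,b}|\la f_a,B'f_b\ra|\le C\sqrt\epsilon\,(\log n)\|B\| .
\]
The claim follows since $\|Q_\fr\|\le1$ and $\|(H_\fr-E)Q_\fr\|\le C\sqrt\eta$.

For the second bound take $z=E+\ii\eta$. By \eqref{eq:factor}, $G_b(x\otimes\Omega)=\sum_k(-M_bl)^kM_bx\otimes\Omega$, whence
\[
(\mathrm{id}\otimes\tau)[G_a^*BG_b]=M_a^*\,(1-\cT_{ab})^{-1}[B]\,M_b .
\]
The inverse has norm at most $C/\eta$ on $S_2$ by \eqref{eq:contr}. Write $B=(1-\cT^0_{ab})[B_{ab}]$, where $\cT^0_{ab}$ is taken at $E$. Then
\[
(1-\cT_{ab})^{-1}[B]=B_{ab}+(1-\cT_{ab})^{-1}(\cT_{ab}-\cT^0_{ab})[B_{ab}],
\]
and $\cT_{ab}-\cT_{ab}^0$ has norm $O(\eta\log n)$ by \eqref{eq:lip}.
\end{proof}

\subsection{Transfer to finite $N$}

Let $\tr_N$ be the normalized partial trace over $\CC^N$, and $G(z)=(\Hb-z)^{-1}$. The next lemma is proved by the polynomial method. The use of concentration in part (ii) follows \cite{CGV}.

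\begin{lem}\label{lem:transfer}
Assume \eqref{eq:size}. The following hold w.o.p.
\begin{itemize}
\item[(i)] If $\Im z,|\Im z_1|,|\Im z_2|\ge N^{-1/50}$, then $\|\tr_NG(z)-M(z)\|\le N^{-1/5}$. The map $B\mapsto\tr_N[G(z_1)BG(z_2)]$ differs from its free counterpart by at most $N^{-1/5}$ in norm on $S_2$.
\item[(ii)] Let $B=B^*\in\CC^{m\times m}$ be deterministic with $\|B\|\le1$, and $Q=|\eta G(E+\ii\eta)|^{1/2}$ with $\eta\ge N^{-1/50}$. Then $\|QBQ\|\le C(\|Q_\fr BQ_\fr\|+N^{-1/200})$.
\item[(iii)] Assume \textup{(\textbf{M1})} and let $E\in\mathcal I$. Fix $k\ge1$ and let $V_1,\dots,V_k$ be independent of each other and of $\Hb$, each a copy of $W$ or an $n\times n$ GUE matrix. If all $|y_j|\ge y\ge N^{-1/100}$, then
\[
\big\|\tr_N\big[G(E+\ii y_0)V_1G(E+\ii y_1)\cdots V_kG(E+\ii y_k)\big]\big\|\le N^{-1/5}(y^{-1}\log^4n)^{k/2}.
\]
\end{itemize}
\end{lem}

\begin{proof}
An $n\times n$ GUE matrix is itself of the form $\sum K_i\otimes X_i$. We keep all coefficients fixed and let the size $N'$ of the $X_i$ vary. For $N^{1/2}\le N'\le n^{20}$ and $x\ge\log n$, Gaussian concentration gives $\mathbb P(\|\Hb\|>x)\le e^{-cN'x^2}$. The functions of $\Hb$ in the lemma are analytic in a strip of width $N^{-1/50}$. On $[-\log n,\log n]$ we replace them by polynomials of degree $N^{1/50}\log^4n$, with error $n^{-\log n}$. The event $\|\Hb\|>\log n$ contributes negligibly to the expectations below, since their total degree is at most $N^{1/10}$.

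Let $\Phi$ be a polynomial of degree at most $N^{1/10}$, and let $N_1\ge N^{1/2}$ be an integer. Suppose that $|\Phi(1/N')|\le\Phi_*$ for all integers $N'\in[N_1,N_1^2]$. These points are $N_1^{-2}$-dense in $[0,1/N_1]$, so Markov's inequality gives
\begin{equation}\label{eq:markov}
|\Phi^{(j)}|\le2\Phi_*(2N^{1/5}N_1)^j\quad\text{on }[0,1/N_1],\qquad j\ge0 .
\end{equation}
In particular, for $N_1=\lceil N^{1/2}\rceil$, the Taylor remainder of order $r$ at the point $1/N$ is at most $2\Phi_*N^{-r/4}$.

For (i) and (iii) let $Y$ be the matrix or the map in question minus its limit as $N'\to\infty$. In (iii) this limit is zero. The entries of $Y$ are linear combinations of normalized traces of words in GUE matrices. By the genus expansion, $\Phi(1/N')=\E\|Y\|_r^r$ is a polynomial for even $r$, and it vanishes to order $r$ at zero. Since $r$ is arbitrary, at $N'=N$ the norm $\|Y\|$ is w.o.p.\ at most $N^{-0.24}$ times any bound that is valid w.o.p.\ for all $N'\in[N_1,N_1^2]$. In (i) we use the trivial bound $2N^{1/25}$. In (iii) put $D=|G(E+\ii y)|$. We have
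\begin{equation}\label{eq:absG}
|x-\ii y|^{-1}\le C\int_y^n\Im\frac1{x-\ii y'}\,\frac{dy'}{y'}\qquad(|x|\le n,\ y\le n/2),
\end{equation}
so part (i), applied to $N'$, gives $\|\tr_{N'}D\|\le C\log n$. Hence $\|D^{1/2}V_jD^{1/2}\|^2\le Cy^{-1}\log^3n$ w.o.p., and the product in (iii) is bounded by $y^{-1}(y^{-1}\log^4n)^{k/2}$.

For (ii) put $\vartheta=\|Q_\fr BQ_\fr\|+N^{-1/200}$. Let $\chi_\vartheta(x)$ be the probability that a binomial variable with parameters $\lceil\vartheta^{-2}\log^2n\rceil$ and $x^2$ exceeds $2\log^2n$. This polynomial maps $[-1,1]$ to $[0,1]$. It is $O(n^{-D})$ for $|x|\le\vartheta$ and every $D$, and it is at least $1/2$ for $2\vartheta\le|x|\le1$. The polynomial $\Phi(1/N')=\E\la\chi_\vartheta(QBQ)\ra$ is even, and $\Phi(0)=O(n^{-D})$. By \eqref{eq:markov} with $j=2$, we get $mN'\Phi(1/N')=o(1)$ for $n^{10}\le N'\le n^{20}$. For these $N'$ the median of $\|QBQ\|$ is therefore at most $2\vartheta$, and $\|QBQ\|\le3\vartheta$ w.o.p.\ by Gaussian concentration.

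Now define $\Phi$ with $\chi_{3\vartheta}$ instead. By \eqref{eq:markov} with $N_1=n^{10}$, its Taylor coefficients of any fixed order are $O(n^{-D})$. The remainder estimate then gives $\Phi(1/N)=O(n^{-D})$ for every $D$. Thus $\|QBQ\|\le6\vartheta$ w.o.p.\ at $N'=N$.
\end{proof}

\section{Regular frames}\label{sec:frames}

\subsection{Definitions}

We fix the parameters in the following order. Put
\[
t_0=N^{-1/200},\qquad\delta=N^{-1/4000}.
\]
Let $\sigma>0$ be any constant with $n^{100\sigma}\le\delta^{-1}$. Let $p\ge2/\sigma$ be an even integer, and put $r=p^4$ and $k_0=4r^2$. Finally let $\kappa=n^{-\nu}$, where $\nu>0$ is sufficiently small in terms of all previous constants. We write
\[
x\lesssim y\quad\text{if}\quad x\le\kappa^{-C}y\ \text{ for large $n$, with $C$ independent of }\nu .
\]
Powers of $\log n$ are $\lesssim1$. A bound $x\lesssim n^{-c}y$ with $c$ independent of $\nu$ implies $x=o(y)$.

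We also fix \emph{data} $(\varsigma,\mu,\beta)$. Here $c\le\varsigma\le C$, $\mu\in\CC$ satisfies $|\mu|\le C$ and $\Im\mu\ge c$, and $\beta:\RR\to\CC$ is a bounded Lipschitz function with $\beta(-y)=\overline{\beta(y)}$ and $|\beta'(y)|\le C/(1+y^2)$. Let $X$ be $\varsigma$ times an $n\times n$ GUE matrix. The letter $V$ stands for $W$ or $X$, and
\[
\ED f(V):=\E f(W)-\E f(X).
\]

A \emph{frame} $(H,E,t,L)$ consists of a deterministic Hermitian $n\times n$ matrix $H$, an energy $E$, a time $t\le t_0$, and a number $L$ between $\log^3n$ and a fixed power of $\log n$. We associate with it
\begin{gather*}
\eta=L^3t,\qquad\ell=n\eta,\qquad\Lambda=|H-E-\ii\eta|,\qquad Q=(\eta/\Lambda)^{1/2},\\
\hG(y)=\Lambda^{1/2}(H-E-\ii y)^{-1}\Lambda^{1/2},\qquad\psi(Z)=\varsigma^2\ell^{-1}\Tr Q^2Z .
\end{gather*}
Thus $Q\le1$ is a soft cutoff to a window with about $\ell$ eigenvalues, and $\psi(\hG(y))=\varsigma^2\la(H-E-\ii y)^{-1}\ra$. Put $y_*=t\Im\mu$, and let $\omega$ be the state whose density matrix is proportional to $\Im(H-E-\ii y_*)^{-1}$. The perturbation seen through the window is
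\[
\hV=\eta^{-1/2}Q\,(V-\omega(V))\,Q .
\]
We compare the covariances of $\hW$ and $\hX$ by means of
\[
R=\ED\,\hV\otimes\hV,\qquad\widetilde R=\ED\,\hV\otimes\hV^t,\qquad\cR[Z]=\ED\,\hV Z\hV,\qquad h=\|R\|_2=\|\widetilde R\|_2 .
\]
The map $\cR$ on $S_2$ is unitarily equivalent to $\widetilde R$.

\begin{defn}[Strands]
A \emph{strand} of length $k\ge2$ is an expression
\[
\hV_1\,\hG(y_1)\,\hV_2\cdots\hG(y_{k-1})\,\hV_k
\]
together with a set of disjoint pairs of \emph{vertices} $1,\dots,k$, called \emph{chords}, such that $1$ and $k$ belong to chords. The two ends of a chord carry the same matrix, which is averaged with $\ED$. The remaining \emph{free} vertices carry independent matrices, each distributed as $W$ or as $X$. There is one exception: a chord joining two neighbouring vertices is called a \emph{tadpole} and stands for
\[
\cR[\hG(y)]-\beta(y)Q^2 .
\]
We denote by $\Theta_k$ the supremum of $\E\|Y\|$ over all strands $Y$ of length $k$ with all $|y_i|\ge\kappa t$. The expectation is over the free vertices.
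\end{defn}

Put $\theta=\delta^3$ if $nt\ge\delta^{-9}$ and $\theta=\delta$ otherwise, and let $\theta_k=\theta n^{-\sigma k/k_0}$. Note that $\eta\le\theta^2$.

\begin{defn}[Regular frame]
A frame is \emph{regular} if
\begin{itemize}
\item[(\textbf{F1})] $\|H-E\|\le L$, \ $\Tr Q^2\le L\ell$, \ $\|\E\hW^2\|\le L$ \ and \ $\E\|\hW\|_2^2\le L^{10}\ell$;
\item[(\textbf{F2})] $|\psi(\hG(y))+\beta(0)-\mu|\le Ln^{-\sigma}(1+y/\eta)$ for $y\ge\kappa t$;
\item[(\textbf{F3})] $\|R\|_p^p+\|\widetilde R\|_p^p\le L^{10}\delta$ \ and \ $h\le L^{10}(\ell\delta^{12}+\delta)$;
\item[(\textbf{F4})] $\Theta_k\le L\theta_k$ for $2\le k\le k_0$.
\end{itemize}
\end{defn}

We record two observations. First, $\hV=\pi(\eta^{-1/2}QVQ)$, where
\[
\pi(Z)=Z-\Tr(\varrho Z)Q^2,\qquad\varrho=\Im\hG(y_*)/\Tr(Q^2\Im\hG(y_*)).
\]
We call $Z$ \emph{centred} if $\Tr\varrho Z=0$. Suppose that $\Tr Q^2\le L\ell$ and that (\textbf{F2}) holds. Then the denominator of $\varrho$ is of order $\ell$, so $\|\varrho\|\le CL^3/\ell$. Also $\Tr\varrho\le C$, because $Q^2\ge1/2$ where $|H-E|\le\eta$, and $\Im\hG(y_*)\le CL^{-3}Q^2$ elsewhere. Since $Z\mapsto\Tr(\varrho Z)Q^2$ is completely positive, interpolation gives
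\begin{equation}\label{eq:centre}
\|\pi\otimes\mathrm{id}\|_{S_j\to S_j}\le CL^{4/j},\qquad1\le j\le\infty .
\end{equation}

Second, under (\textbf{F1}) each factor of a strand has norm $\lesssim1$, in the sense of moments. To \emph{open} a chord that is not a tadpole means to write $\ED$ as a difference and to pull the two expectations out of the norm. Call a chord \emph{minimal} if no other chord lies entirely between its ends. If the other chords are opened, then the part of the strand spanned by a minimal chord is again a strand, with independent free vertices. The expected norm of the whole strand is $\lesssim$ that of this part.

\subsection{The initial frame and the induction step}

\begin{pr}[Initial frame]\label{pr:init}
Assume \textup{(\textbf{M1})--(\textbf{M2})} and let $x\in\mathcal I$. Let $H$ be an independent copy of $K_0+\sqrt s\,W$ with $1-t_0\le s\le1$, and let $M$ solve \eqref{eq:MDE} with $s\Gamma$. Put $A=\Im M(x)$ and, for $y\ge0$,
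\[
\varsigma^2=\frac{\la A\,\Gamma[A]\ra}{\la A\ra^2},\qquad
\beta(y)=\frac{\la A\,\Gamma[M(x+\ii y)]\ra}{\la A\ra}-\varsigma^2\la M(x+\ii y)\ra,\qquad
\mu=\varsigma^2\la M(x)\ra+\beta(0).
\]
With these data the frame $(H,x,t_0,\log^3n)$ is regular w.o.p.
\end{pr}

\begin{proof}
The choice of $\varsigma$ makes $\beta(0)$ real. By \eqref{eq:lip} the data are admissible and Lipschitz in $x$. Lemma~\ref{lem:transfer}(i) gives (\textbf{F2}), and with \eqref{eq:absG} it gives $\|\tr_NQ^2\|\le C\eta\log n$. We have $\E WZW=\Gamma[\tr_NZ]$, and
\begin{equation}\label{eq:VV}
\E\,\omega(V)^2\le\|\E V\otimes V\|\le C/N .
\end{equation}
This proves (\textbf{F1}). It also shows that the subtraction of $\omega(V)$ changes $R$, $\widetilde R$ and all strands by $\lesssim N^{-1/3}$ in operator norm, so we ignore it for these bounds.

The map $Z\mapsto\E VZV$ is bounded on $S_2$ and has rank at most $m^2$. By \eqref{eq:centre}, $h\le L^Cm/\eta\le\ell\delta^{12}$. By \eqref{eq:VV}, $\|R\|\le\delta^2$. Next, with respect to normalized Hilbert--Schmidt norms,
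\[
\cR=\mathcal K\,\Gamma_0\,\mathcal K^*,\qquad\mathcal K[B]=\eta^{-1/2}QBQ,\qquad\Gamma_0[B]=\Gamma[B]-\varsigma^2\la B\ra ,
\]
and $\|\mathcal K\|^2\le C\log n$. Let $\la AB\ra=0$. Split $Q^2$ spectrally at the level $\zeta=\eta^{1/3}$. The upper part is at most $Q^4/\zeta=(\eta/\zeta)\Im(H-x-\ii\eta)^{-1}$. Lemmas~\ref{lem:therm} and \ref{lem:transfer}(i) give
\[
\eta^{-1}\la B^*Q^2BQ^2\ra\le C(\zeta+\eta\zeta^{-2})(\log n)\la B^*B\ra .
\]
Thus $\mathcal K$ has norm at most $\eta^{1/7}$ on the orthogonal complement of $A$. Since $\la A\,\Gamma_0[A]\ra=0$, we get $\|\widetilde R\|\le\eta^{1/8}\le\delta^2$. This proves (\textbf{F3}).

For (\textbf{F4}) it suffices to bound the part spanned by a minimal chord. If it contains $j\ge1$ free vertices, it equals $\eta^{j/2}Q\,\Gamma_0[\tr_N(GV_1\cdots V_jG)]\,Q$, where the $G$ are resolvents of $H$. This is $\lesssim N^{-1/5}$ by Lemma~\ref{lem:transfer}(iii). A tadpole equals $QBQ+O(N^{-1/5})$ with $B=\Gamma_0[M(x+\ii y)]-\beta(y)$, and $\la AB\ra=0$. By Lemmas~\ref{lem:therm} and \ref{lem:transfer}(ii) its norm is at most $C\eta^{1/4}\log n\le\delta^4$.
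\end{proof}

\begin{pr}[Descent]\label{pr:descent}
There is a constant $C_1$ with the following property. Let $(H,E,t,L)$ be regular with $t\ge n^{-1+9\sigma}$. Put $s=(1-\kappa)t$ and
\[
H'=H+\sqrt s\,W,\qquad E'=E+\sqrt s\,\omega(W)-s\Re\mu,\qquad t'=\kappa t,\qquad L'=L^{C_1}.
\]
Then $(H',E',t',L')$ is regular w.o.p., with the same data.
\end{pr}

In both propositions the proofs give (\textbf{F1})--(\textbf{F4}) with a factor two to spare.

\section{Proof of the descent}\label{sec:descent}

In this section $O(x)$ denotes a quantity of norm $\lesssim x$. The objects $Q$, $\Lambda$, $\omega$, $\psi$ and $\hV$ always refer to the old frame. Put $\eps=(L^{10}\delta)^{1/p}$. Then
\[
\|R\|_p\le\eps,\qquad\|\widetilde R\|_p\le\eps,\qquad n^{-\sigma/2}\le\eps\le n^{-\sigma/p}.
\]

\subsection{Gaussian estimates}

Write $\hX=X^\circ-\xi Q^2$ with $X^\circ=\eta^{-1/2}QXQ$ and $\xi=\eta^{-1/2}\omega(X)$. We have
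\begin{equation}\label{eq:gue}
\E X^\circ ZX^\circ=\psi(Z)Q^2,\qquad\E\Tr(X^\circ Z)\Tr(X^\circ Z')=\psi(ZQ^2Z'),\qquad\E\xi^2\lesssim\ell^{-2}.
\end{equation}
Every second order It\^o term will be split according to
\begin{equation}\label{eq:split}
\E\,\hW\otimes\hW=R+\E\,X^\circ\otimes X^\circ-\E\big[\xi Q^2\otimes\hX+\xi\hX\otimes Q^2+\xi^2Q^2\otimes Q^2\big].
\end{equation}
We call these the $\Delta$-part, the GUE part and the $\xi$-part. Since $\|\E X^\circ\otimes X^\circ\|\le C/\ell$, it follows that $\|\E\hW\otimes\hW\|\lesssim\eps$, and that for deterministic $D$
\begin{equation}\label{eq:var}
\E|\Tr D\hW|^2\lesssim\eps\|D\|_1^2,\qquad\E|\Tr D\hX|^2\lesssim\ell^{-1}\|D\|_2^2,\qquad\E|\Tr D\hW|^2\lesssim(h+\ell^{-1})\|D\|_2^2 .
\end{equation}
Define $\phi\ge0$ by
\[
\phi^2=\ell^{-1}\sup_{\|x\|=1}\|\ED\,\hV\otimes\hV x\|_2^2 .
\]
Equivalently, $\ell\phi^2$ is the norm of a partial trace of $R^2$ or of $\widetilde R^2$.

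\begin{lem}\label{lem:floor}
We have $\phi\lesssim\theta n^{-4\sigma}$. If $\|D\|_2\lesssim\ell^{-1/2}$ and $\|U_1\|,\|U_2\|\le1$, then
\begin{equation}\label{eq:floor}
\big(\E|\Tr D\hV|^2\big)^{1/2}\lesssim n^{-4\sigma},\qquad\|\ED\Tr(D\hV)\hV\|\lesssim\phi,\qquad\E\|\cR[U_1\hX U_2]\|\lesssim\phi .
\end{equation}
\end{lem}

\begin{proof}
Clearly $\ell\phi^2\le h^2$. By duality and \eqref{eq:var},
\[
\sum_i\|\E(\hV x)_i\hV\|_2^2\lesssim(h+1)\,\E\|\hV x\|^2,
\]
so also $\ell\phi^2\lesssim h+1$. If $nt\ge\delta^{-9}$, the second bound gives $\phi^2\lesssim\delta^9$. Otherwise $h\lesssim\delta$, and the first bound gives $\phi\lesssim\delta n^{-4\sigma}$. In both cases $(h+1)/\ell\lesssim n^{-8\sigma}$, which proves the first estimate in \eqref{eq:floor}. The second is the Cauchy--Schwarz inequality. For the Gaussian matrix $Y=\cR[U_1\hX U_2]$ and a unit vector $x$,
\[
\E\|Yx\|^2=\sum_j\E\big|\Tr\hX U_2\cR[xe_j^*]U_1\big|^2\lesssim\ell^{-1}\sum_j\|\cR[xe_j^*]\|_2^2\le\phi^2 .
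\]
The same holds for $Y^*$, and the third estimate follows.
\end{proof}

\subsection{The flow and a priori bounds}

Let $W_u$ be a Brownian motion with $W_1$ distributed as $W$. For $0\le u\le u_*:=s/\eta\le L^{-3}$ put
\[
H_u=H+\sqrt\eta\,W_u,\qquad E_u=E+\sqrt\eta\,\omega(W_u)-\eta u\Re\mu .
\]
At time $u_*$ these are $H'$ and $E'$. For a \emph{label} $y\ge\kappa^2t$ put $y_u=y+\eta(u_*-u)\Im\mu$ and
\[
\hG_u(y)=\Lambda^{1/2}(H_u-E_u-\ii y_u)^{-1}\Lambda^{1/2}.
\]
For negative labels we set $(-y)_u=-y_u$, so that $\hG_u(-y)=\hG_u(y)^*$. We usually omit the subscript $u$ of $\hG_u$. For $y>0$ It\^o's formula gives
\begin{equation}\label{eq:ito}
d\hG=-\hG\,d\hW_u\,\hG+\hG\,\mathcal D\,\hG\,du,\qquad\mathcal D=\E[\hW\hG\hW]-\mu Q^2,
\end{equation}
where the expectation is over an independent copy of $W$.

Let $\Theta_k(u)$ be defined with the propagators $\hG_u(y)$, all labels being allowed. A tadpole with label $y$ keeps the counterterm $\beta(y)Q^2$ at all times. We stop the process when one of the following bounds becomes an equality:
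\begin{equation}\label{eq:stop}
\|\hW_u\|\le\tfrac14,\qquad\max_{k\le k_0}\frac{\Theta_k(u)}{\theta_k}\le3L,\qquad\sup_{y\ge\kappa^2t}\frac{|\psi(\hG_u(y))+\beta(0)-\mu|}{n^{-\sigma}(1+y/\eta)}\le3L .
\end{equation}
At time zero the last two bounds hold with $2L$, since $\kappa t\le y_0\le y+Ct$ and $t\le\theta^2$. W.o.p.\ $\|\hW_u\|\le\sqrt{u_*L}\log n=o(1)$ for all $u\le u_*$. Until Lemma~\ref{lem:cons} is proved, all statements refer to times before stopping.

We have $H_u-E_u=H-E+\Lambda^{1/2}D\Lambda^{1/2}$ with $\|D\|\le1/2$. For any Hermitian matrix of this form the resolvent $G$ satisfies
\begin{equation}\label{eq:apriori}
\|\Lambda_y^{1/2}G(\ii y)\Lambda_y^{1/2}\|\le2\quad(y\ge\eta),\qquad\|\Lambda^{1/2}G(z)\Lambda^{1/2}\|\le\frac{C\eta}{|\Im z|}\quad(|z|\le\eta),
\end{equation}
where $\Lambda_y=|H-E-\ii y|$. The first bound is a Neumann series. The second follows from the first and
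\[
G(z)=G(\ii\eta)+(z-\ii\eta)G(\ii\eta)^2+(z-\ii\eta)^2G(\ii\eta)G(z)G(\ii\eta).
\]
Consequently $\|\hG(y)\|\le C(1+\eta/|y|)\lesssim1$ and $\|Q\hG(y)\|\lesssim(\eta/|y|)^{1/2}$. By \eqref{eq:split} and \eqref{eq:stop},
\begin{equation}\label{eq:D}
\mathcal D=\big(\cR[\hG]-\beta(y)Q^2\big)+\lambda Q^2+O(\ell^{-1}),\qquad\lambda:=\psi(\hG)+\beta(y)-\mu ,
\end{equation}
and $|\lambda|\lesssim\min(1,n^{-\sigma}y/\eta)$. In particular
\begin{equation}\label{eq:drift}
\|\mathcal D\hG\|+\|\hG\mathcal D\|\lesssim n^{-\sigma/2}\le\eps .
\end{equation}

\subsection{Conservation of strands}

The following lemma closes the hierarchy.

\begin{lem}[Long strands]\label{lem:long}
For $k=k_0+1$ and $k=k_0+2$ we have $\Theta_k(u)\lesssim\theta n^{-3\sigma}\le\theta_k$.
\end{lem}

\begin{proof}
A \emph{ladder} is a set of $r$ chords without counterterms such that all left ends precede all right ends, and the right ends occur in the same order as the left ends or in the reverse order. A product containing a ladder is $O(n^2\eps^r)$. To see this, open the other chords, condition on all other matrices, and cut the product between the left and the right ends into $Y_1Y_2$. Depending on the order, the average of $Y_1\otimes Y_2$ is a product containing $r$ factors $R$, or that of $Y_1\otimes Y_2^t$ is a product containing $r$ factors $\widetilde R$. Each entry of $Y_1Y_2$ is a sum of $n$ entries of this tensor product, which proves the claim. Our choice of $r$ gives $n^3\eps^r\le n^{-p}$.

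Consider a strand of length $k$. If two chords span disjoint intervals, then so do two minimal chords. Their lengths are at most $k_0$, so the strand is $O(\theta^2)$ by \eqref{eq:stop} and H\"older's inequality. Otherwise all chords pass over a common propagator, and at most one is a tadpole. If there are more than $r^2$ chords, the Erd\H{o}s--Szekeres theorem provides a ladder, and we are done.

In the remaining case the chords through $1$ and $k$ cover the strand, so one of them spans at least $j:=rp^2$ free vertices. Open the other chords and condition on everything except $j$ such vertices. It remains to bound
\[
Y=\cR[U_0\hV_1U_1\cdots\hV_jU_j]
\]
for deterministic $U_i$, which we normalize by $\|U_i\|\le1$. Put $F=\Tr(YY^*)^{p/2}$. If some $V_i$ is distributed as $X$, then $\E F\lesssim n\phi^p$ by \eqref{eq:floor}. If all are distributed as $W$, we expand the product of differences and obtain
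\[
\E F\lesssim n\phi^p+|\ED_{V_1}\cdots\ED_{V_j}F| .
\]
The matrix $V_i$ occurs once in each of the $p$ factors of $F$. By Wick's formula and telescoping, $\ED_{V_i}F$ is a bounded sum of terms in which two of these occurrences form a chord, while the others are paired by ordinary Gaussian expectations. Doing this for every $i$ produces $j$ chords. At least $j/p^2=r$ of them connect the same two factors, and these form a ladder. So the last term is $O(n^3\eps^r)$, and
\[
\E\|Y\|\lesssim n^{1/p}\phi+n^{-1}\lesssim\theta n^{-3\sigma}.\qedhere
\]
\end{proof}

A \emph{merged propagator} is a product $\hG(y_1)Q^2\hG(y_2)\cdots Q^2\hG(y_j)$ with $2\le j\le k_0$. When it replaces the propagator of a tadpole, the counterterm is omitted.

\begin{lem}[Merged propagators]\label{lem:merge}
If some propagators of a strand of length $k\le k_0+2$ are replaced by merged ones, its expected norm is $\lesssim\theta_k$. If the only merged propagator is $\hG(y)Q^2\hG(y)$, the bound is $\theta_k\eta/|y|+\eta$. Moreover,
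\begin{equation}\label{eq:psi2}
\psi\big(\hG(y)Q^2\hG(y')\big)=\frac{2\eta\Im\mu}{|y_u|+|y'_u|}\,\mathbf 1(yy'<0)+O(n^{-\sigma}).
\end{equation}
\end{lem}

\begin{proof}
Let $f$ be a Banach space valued function that is analytic and bounded by $n^C$ on the disc $|w-y|\le|y|/2$, and bounded by $\vartheta\ge n^{-1}$ on the segment from $y$ to $1.1y$. Its Taylor polynomial of degree $C'\log n$ approximates it on the segment within $n^{-1}$. Markov's inequality gives
\begin{equation}\label{eq:der}
\|f^{(j)}(y)\|\lesssim|y|^{-j}\vartheta .
\end{equation}
By the resolvent identity
\[
\hG(y)-\hG(y')=\ii\eta^{-1}(y_u-y'_u)\,\hG(y)Q^2\hG(y'),
\]
a merged propagator is, up to a phase, $\eta^{j-1}$ times a divided difference of $\hG$ in the variable $y_u$. Let $f(y)$ be the strand as a function of the label concerned. If this label belongs to a tadpole, we replace $\beta(y)$ by the constant $\beta(0)$, which drops out of divided differences. By \eqref{eq:stop} and Lemma~\ref{lem:long}, $\E\|f(y)\|\lesssim\theta_k+|y|$.

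For labels of equal sign, divided differences are averages of derivatives, and \eqref{eq:der} applies. For labels of both signs we use the recursive definition, always dividing by the difference of two points of opposite signs. This difference is $\gtrsim\eta$ and exceeds the modulus of either label. Several merged propagators are treated one after the other. The same argument applied to the last bound in \eqref{eq:stop} gives \eqref{eq:psi2}.
\end{proof}

\begin{lem}\label{lem:cons}
W.o.p.\ the process is not stopped before $u_*$.
\end{lem}

\begin{proof}
Let $Y$ be a strand of length $k\le k_0$, and apply It\^o's formula. The integrand $Y'$ of the martingale part $\mathcal M$, evaluated in the direction of an independent copy of $W$, is a sum of strands of length $k+1$. Pass to Hermitian dilations. For even $j$, It\^o's formula and H\"older's inequality give
\[
\frac d{du}\E\Tr\mathcal M^j\le j^2(\E\Tr\mathcal M^j)^{1-2/j}(\E\Tr Y'^j)^{2/j},
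\]
where $\E$ includes the free vertices. Taking $j$ large and using Doob's inequality, we see that w.o.p.\ the norm of $\mathcal M$, averaged over the free vertices, stays $\lesssim\theta_{k+1}$.

The drift consists of the terms containing $\mu$ in \eqref{eq:ito} and of all ways of inserting a pair of vertices. We split the pair by \eqref{eq:split}. When both vertices lie in the same propagator, we group the terms as in \eqref{eq:D}. There are four kinds of contributions.
\begin{enumerate}
\item The $\Delta$-parts are strands of length $k+2$, so they are $O(\theta_{k+2})$.
\item The $\xi$-parts are $O(\ell^{-1}\theta_k)$ by \eqref{eq:gue} and Lemma~\ref{lem:merge}.
\item Within one propagator there remains $\lambda\hG Q^2\hG$. By Lemma~\ref{lem:merge} it contributes $O(n^{-\sigma}\theta_k+\eta)$.
\item The GUE part for two different propagators replaces the piece $\hG(y)\cdots\hG(y')$ between them by $\hG(y)Q^2\hG(y')$ times the scalar loop $\psi(\hG(y)\cdots\hG(y'))$.
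\end{enumerate}
Consider the last kind. As a function of any one of its vertices, the loop has the form $\Tr D\hV$ with $\|D\|_2\lesssim\ell^{-1/2}$. If some chord has exactly one end in the loop, we open the other chords, and the term is $O(\phi)$ by \eqref{eq:floor}. Otherwise the part outside the loop is a strand with a merged propagator, so it is $O(\theta)$. The loop is then $O(\theta)$ if it contains a chord, and $O(n^{-4\sigma})$ by \eqref{eq:floor} if it contains a free vertex. In all cases the contribution is $O(\theta n^{-4\sigma})$.

Thus $\E\|Y\|$ increases by at most $O(n^{-\sigma/k_0}\theta_k)=o(\theta_k)$.

Finally consider $\psi(\hG(y))$. Its martingale part is $O(n^{-4\sigma})$ by \eqref{eq:floor}. Its drift is $O(\theta+\ell^{-1}+n^{-2\sigma}y/\eta)$ by \eqref{eq:D} and \eqref{eq:psi2}. So no bound in \eqref{eq:stop} is attained.
\end{proof}

\subsection{Evolution of the covariance}

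Let $\eta'=L'^3t'$, $\ell'$ and $Q'$ belong to the new frame. Define
\[
P_u=\int_{\eta'}^n\Im\hG_u(y)\,\frac{dy}y\ge0,\qquad U=Q'Q^{-1}.
\]
By \eqref{eq:absG} and \eqref{eq:apriori},
\begin{equation}\label{eq:U}
U^*U\le C(\eta'/\eta)P_{u_*},\qquad\|U\|\le C,\qquad\|P_u\|\lesssim1,\qquad\|P_0\|\le L^C .
\end{equation}
By \eqref{eq:drift} the drift of $P_u$ is $O(\eps)$. Hence $\psi(P_{u_*})\le\psi(P_0)+1\le L^C$ w.o.p. The point of the next two lemmas is that their main terms lose only powers of $L$, and no power of $\kappa$. The exponents in $L^C$ do not depend on $C_1$.

\begin{lem}\label{lem:eth}
Let $\cG=\hG_u(y)Q^2\hG_u(y')$ with $|y|,|y'|\ge\eta'$. There are deterministic matrices $D_u$ with $\|D_u\|_2\le L^C\sqrt\ell$ such that for every deterministic centred $B$, w.o.p.\ for all $u\le u_*$,
\begin{equation}\label{eq:eth}
\Tr\cG B=\Tr D_uB+O\big(\sqrt{\eps\ell}\,\|B\|_2\big),\qquad\Tr P_uBP_uB^*\le L^C\|B\|_2^2 .
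\end{equation}
\end{lem}

\begin{proof}
We have $\|\cG\|_2\lesssim\sqrt\ell$. By the first bound in \eqref{eq:var}, the martingale part of $\Tr\cG B$ is $O(\sqrt{\eps\ell}\|B\|_2)$. By \eqref{eq:split} and \eqref{eq:drift}, its drift is
\[
\psi(\cG)\Tr\cG B+O(\eps\sqrt\ell\,\|B\|_2).
\]
If $yy'>0$, then \eqref{eq:psi2} gives the first claim with $D_u=\cG|_{u=0}$. If $y>0>y'$, then by \eqref{eq:psi2} the product $(y_u-y_u')\Tr\cG B$ is conserved up to the stated error. Its initial value is $-\ii\eta\Tr(\hG_0(y)-\hG_0(y'))B$. Let $\hG_*$ be the propagator of the old frame at height $y_*$. Since $B$ is centred, $\Tr(\hG_*-\hG_*^*)B=0$, so we may take
\[
D_u=\frac{-\ii\eta}{y_u-y'_u}\Big[\big(\hG_0(y)-\hG_*\big)-\big(\hG_0(y')-\hG_*^*\big)\Big].
\]
Now $y_0-y_*=y-\kappa t\Im\mu\in[0,y]$, and similarly for $y'$. The resolvent identity gives $\|D_u\|_2\le L^C\sqrt\ell$.

In It\^o's formula for $\Tr P_uBP_uB^*$, all terms except the GUE part are $O(\sqrt\eps\|B\|_2^2)$. The GUE part is an integral, of total weight at most $C\log^2n$, of expressions $\ell^{-1}\Tr(\cG B)\Tr(\cG'B^*)$. By the first claim it is at most $L^C\|B\|_2^2$.
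\end{proof}

\begin{lem}\label{lem:cov}
Let $F_j=\Tr[(P_u\otimes P_u)R]^j$ and $\widetilde F_j=\Tr[(P_u\otimes P_u^t)\widetilde R]^j$. W.o.p., at $u=u_*$,
\[
F_p+\widetilde F_p\le L^C\delta+O(\theta),\qquad F_2\le L^Ch^2+O(\theta),\qquad\Tr(P_u\otimes P_u)R^2\le L^Ch^2 .
\]
\end{lem}

\begin{proof}
The bounds hold at $u=0$ by \eqref{eq:U}. The last quantity changes by $O(\sqrt\eps h^2)$, because of \eqref{eq:var}, \eqref{eq:drift} and $\|\E\hW\otimes\hW\|\lesssim\eps$.

Let $j\in\{2,p\}$. We treat $F_j$; the argument for $\widetilde F_p$ is the same. By H\"older's inequality, \eqref{eq:var} and \eqref{eq:drift}, the martingale part, the first order drift and the $\xi$-parts are $O(\sqrt\eps\|R\|_j^j)$.

\emph{The $\Delta$-parts.} They have the form $\ED\Tr\hV^{(a)}Z_1\hV^{(b)}Z_2$. Here $a,b$ indicate the tensor leg, and $Z_1,Z_2$ are products of $i$ and $j-i$ factors $R$ with elementary tensors of norm $\lesssim1$. If $i=0$, the legs are different and the term is $O(\eps\|R\|_j^j)$. For $1\le i<j$, consider the map $Z\mapsto\ED\hV^{(a)}Z\hV^{(b)}$. Its norm on $S_2$ is $\|R\|$ or $\|\widetilde R\|$, and its norms on $S_1$ and $S_\infty$ are $\lesssim1$. By interpolation its norm on $S_{j/i}$ is $\lesssim\eps^{2/p}$. So these terms are $O(\eps^{2/p}\|R\|_j^j)$.

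\emph{GUE parts with different legs.} Write $F_j=\ED_{V_1}\cdots\ED_{V_j}(\Tr P_u\hV_1\cdots P_u\hV_j)^2$. By the second identity in \eqref{eq:gue}, the two traces are joined into $\psi(\hG Y\hG)$. Here $Y$ is an integral of strands of length $2j$ with one merged propagator in the middle, and every chord passes over that propagator. By Lemma~\ref{lem:merge} these terms are $O(\theta)$.

\emph{GUE parts with equal legs, $j=p$.} They have the form $\Tr\mathcal P[Z_1]Z_2$ with $1\le i<p$, where $\mathcal P[Z]=\E X^{\circ(a)}ZX^{\circ(a)}$ has norm $\lesssim1$ on every Schatten class. Write $Z_1=Z_3Z_4$, where $Z_3$ is an elementary tensor times the first factor $R$. By \eqref{eq:gue} and the definition of $\phi$, we have $\|\mathcal P[Z_3Z_3^*]\|\lesssim\phi^2$. Writing $\mathcal P[Z_3Z_4]$ as a row times a column, we get
\[
\|\mathcal P[Z_1]\|_{p/i}\le\big\|\mathcal P[Z_3Z_3^*]^{1/2}\big\|_p\,\big\|\mathcal P[Z_4^*Z_4]^{1/2}\big\|_{p/(i-1)}\lesssim n^{2/p}\phi\,\eps^{i-1}.
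\]
Here we may assume $i\le p/2$, since $\Tr\mathcal P[Z_1]Z_2=\Tr Z_1\mathcal P[Z_2]$; then all Schatten exponents involved are at least one. So these terms are $O(\theta)$.

\emph{GUE parts with equal legs, $j=2$.} They are integrals of $\ell^{-1}\Tr P_u\mathcal N[\cG]P_u\mathcal N[\cG']$, where $\mathcal N[D]=\ED\Tr(D\hV)\hV$. The entries of $\mathcal N[\cG]$ are $\Tr\cG B_{xy}$ with deterministic centred matrices $B_{xy}$ satisfying $\sum\|B_{xy}\|_2^2=h^2$. By the first part of \eqref{eq:eth},
\[
\|\mathcal N[\cG]-\mathcal N[D_u]\|_2\lesssim\sqrt{\eps\ell}\,h .
\]
The matrix $\mathcal N[D_u]$ is deterministic and centred, and $\|\mathcal N[D_u]\|_2\le L^C\sqrt\ell\,h$. By the second part of \eqref{eq:eth} and the Cauchy--Schwarz inequality, these terms are at most $L^Ch^2$.
\end{proof}

\subsection{Change of frame}

\begin{proof}[Proof of Proposition~\ref{pr:descent}]
We write $P=P_{u_*}$, and we take $C_1$ larger than all exponents in the bounds $L^C$ below. Condition (\textbf{F2}) follows from \eqref{eq:stop}. The bound on $\|H'-E'\|$ is clear, and $\Tr Q'^2\le C\ell'\psi(P)\le L^C\ell'$ by \eqref{eq:U}. Hence \eqref{eq:centre} holds for the new centring map $\pi'$. The new vertices are
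\[
\hV'=\pi'(\check V),\qquad\check V=(\eta/\eta')^{1/2}U\hV U^* .
\]

\emph{Condition} (\textbf{F1}). By \eqref{eq:U}, \eqref{eq:split} and the bound on tadpoles,
\[
\|\E\check W^2\|\le C\|\E\hW P\hW\|\le C(\log n+\psi(P))\le L^C .
\]
Since $\Tr\varrho'\le C$, centring increases this by at most a constant factor. Write $\hW$ as a Gaussian series with at most $n^2$ centred coefficients, and apply \eqref{eq:eth} to each of them. This gives $\E\|\check W\|_2^2\le L^C(\eta'/\eta)\E\|\hW\|_2^2\le L^C\ell'$. Centring costs a factor $CL'^4$.

\emph{Condition} (\textbf{F3}). Suppose first that $nt\ge\delta^{-9}$, so that $\theta=\delta^3$. By \eqref{eq:centre}, \eqref{eq:U} and Lemma~\ref{lem:cov},
\begin{gather*}
\|R'\|_p^p+\|\widetilde R'\|_p^p\le CL'^8(F_p+\widetilde F_p)\le L'^9\delta,\\
h'\le CL'^4\,\frac{\eta'}\eta\,F_2^{1/2}\le L'^5(\ell'\delta^{12}+\delta).
\end{gather*}
If $nt<\delta^{-9}$, then $h\le2L^{10}\delta$. We use $\|U\|\le C$ on one side and the first bound in \eqref{eq:U} on the other, and get
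\[
h'^2\le CL'^8\Tr(P\otimes P)R^2\le L'^9\delta^2 .
\]
The Schatten $p$-norms of $R'$ and $\widetilde R'$ are at most $h'$.

\emph{Condition} (\textbf{F4}). We have $U^*\hG'(y)U=(\eta'/\eta)\hG_{u_*}(y)$ and $UQ^2U^*=Q'^2$. Moreover,
\[
\hV'=(\eta/\eta')^{1/2}\,U\big(\hV-\Tr(D\hV)Q^2\big)U^*,
\]
where $D$ is a multiple of order $\ell^{-1}$ of $\Im\hG_{u_*}(t'\Im\mu)$. By the resolvent identity, $\|D\|_2\lesssim\ell^{-1/2}$ and $\|D\|_1\lesssim1$. A new strand of length $k$ therefore equals $(\eta'/\eta)^{k/2-1}UYU^*$, where $Y$ is the old strand at time $u_*$ with each $\hV$ replaced by $\hV-\Tr(D\hV)Q^2$. We expand these differences. The main term has expected norm at most $3L\theta_k$. A term in which an end of a chord is replaced by $\Tr(D\hV)Q^2$ is $O(\phi)$ by \eqref{eq:floor}. A term in which only free vertices are replaced is $O(n^{-4\sigma}\theta)$ by \eqref{eq:floor} and Lemma~\ref{lem:merge}. Thus $\Theta_k'\le CL\theta_k$. Since $\theta$ does not decrease, the proof is complete.
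\end{proof}

\section{Proof of the local law and of universality}\label{sec:univ}

We use the following result.

\begin{thm}[{\cite[Theorem 2.2]{LSY} and the remark after it}]\label{thm:LSY}
Fix $c,C>0$. Let $H$ be a deterministic Hermitian matrix with $\|H\|\le n^C$. Let $n^{-1+c}\le g\le n^{-c}$ and $G\le n^{-c}$, and suppose that $c\le\Im\la(H-x-\ii y)^{-1}\ra\le C$ for $|x-E|\le G$ and $g\le y\le10$. Let $gn^c\le t\le n^{-c}G^2$. Then the matrix $H+\sqrt t\,\mathrm{GUE}$ satisfies $\mathcal C(O,E)\to\mathcal C_{\sin}(O)$ for $O\in C_c^\infty(\RR^k)$. Here $\rho$ is the density of the free convolution of the eigenvalue distribution of $H$ with the semicircle law of variance $t$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:kron}]
\emph{Step 1: regular frames at all energies.} Put $t_j=\kappa^jt_0$ and $H_j=K_0+W_{1-t_j}$, where $W_u$ is again the Brownian motion. Let $t$ be the first $t_j$ below $n^{-1+9\sigma}$, and let $H$ be the corresponding matrix. The number of steps is bounded, and $t\ge n^{-1+8\sigma}$. For $x\in\mathcal I$, Propositions~\ref{pr:init} and \ref{pr:descent} give w.o.p.\ a regular frame $(H,E(x),t,L)$ with the data of $x$. All quantities involved are $n^C$-Lipschitz in $x$, so this holds for all $x$ at once. The function $E(x)$ is continuous, and $|E(x)-x|\le C\sqrt{t_0}\log n\le\delta^8$. By the intermediate value theorem, every $E$ in a fixed neighbourhood of $\mathcal I'$ is the energy of a regular frame. By (\textbf{F2}) and \eqref{eq:lip}, for all such $E$,
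\begin{equation}\label{eq:ll}
\big|\la(H-E-\ii y)^{-1}\ra-\la M(E)\ra\big|\le n^{-\sigma/2},\qquad\kappa t\le y\le\eta .
\end{equation}

If we start from the variance $1-t_0+t$ instead of $1-t_0$, then $H$ is distributed as $\Hb$. Take $\sigma<\gamma/10$ and integrate the imaginary part of \eqref{eq:ll} at $y=t$ over $E\in\mathcal J$. This counts the eigenvalues in $\mathcal J$ up to an error $O(nt\log n)$, since \eqref{eq:ll} also bounds the number of eigenvalues in each interval of length $t$. Part (i) follows.

\emph{Step 2: comparison with GUE.} We return to the first choice, so that $\Hb=H+\sqrt t\,W$ in distribution, and we condition on $H$. Let $|E-E_0|\le2b$. The data of the frame at $E$ differ by $O(\delta^8)$ from those of the point $x=E_0$. We use the latter for all these $E$. This changes $\varrho$ by at most $n^{C\sigma}\delta^8$ in trace norm. Since $\ell\le n^{10\sigma}$, we still have $\|\E\hW^2\|\le2L$ and
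\begin{equation}\label{eq:last}
\Tr Q^2+\E\|\hV\|_2^2\le n^{C\sigma},\qquad h+\|\cR[\hG(\eta)]-\beta(0)Q^2\|\le n^{C\sigma}\delta .
\end{equation}
Fix nonnegative $f_1,\dots,f_k\in C_c^\infty(\RR)$ and put $\mathcal F(Y)=\prod_i\Tr f_i(nY)$. Write $\omega_E$ for the state of the frame at $E$. For $0\le s\le1$ let
\[
V_s=\sqrt s\,W+\sqrt{1-s}\,X,\qquad Y_s=H-E+\sqrt t\,(V_s-\omega_E(V_s))+st\beta(0).
\]
We claim that
\begin{equation}\label{eq:gft}
|\E\mathcal F(Y_1)-\E\mathcal F(Y_0)|\le n^{C_k\sigma}\delta .
\end{equation}
We choose $\sigma$ so small that the right-hand side is $o(1)$.

By the Helffer--Sj\"ostrand formula, $\Tr f_i(nY_s)$ is an integral of $\ell^{-1}\Tr Q^2\mathsf G$, where $\mathsf G=\Lambda^{1/2}(Y_s-\zeta/n)^{-1}\Lambda^{1/2}$, over a compact set of $\zeta$ with a weight bounded by $C|\Im\zeta|^4$. W.o.p.\ \eqref{eq:apriori} applies and gives $\|\mathsf G\|\le C\ell/|\Im\zeta|$. The resolvent identity reads
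\[
\mathsf G-\hG(\eta)=-\mathsf G\big(L^{-3/2}\hV_s+aQ^2\big)\hG(\eta),\qquad|a|\le C .
\]
Since $\|\cR[Z]\|\le h\|Z\|_2$, the bounds \eqref{eq:last} give
\[
\|\cR[\mathsf G]-\beta(0)Q^2\|\le n^{C\sigma}\delta/|\Im\zeta| .
\]
By Gaussian integration by parts, each term of $\frac d{ds}\E\mathcal F(Y_s)$ contains one of the factors
\[
\ell^{-1}\Tr Q^2\mathsf G\big(\cR[\mathsf G]-\beta(0)Q^2\big)\mathsf G,\qquad\ell^{-2}\,\ED\Tr(\mathsf GQ^2\mathsf G\hV)\Tr(\mathsf G'Q^2\mathsf G'\hV),
\]
where $\mathsf G'$ has another spectral parameter. After integration both are at most $n^{C\sigma}\delta$, and each of the other factors is at most $n^{C\sigma}$. This proves \eqref{eq:gft}.

\emph{Step 3: removing the shift.} Consider the map $E\mapsto E+\sqrt t\,\omega_E(V)$. By \eqref{eq:VV} it moves each point by $o(b)$ w.o.p. We also have $t\beta(0)=o(b)$. Furthermore $\sqrt t\,\partial_E\omega_E(V)=\Tr D\hV$, where $D$ is a multiple of size at most $C/\ell$ of $\Im(\hG(y_*)Q^2\hG(y_*))$. By \eqref{eq:var} the derivative of the map is $1+o(1)$ w.o.p. Put
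\[
\mathcal A_V(b')=\frac1{2b}\int_{|E-E_0|\le b'}\E\mathcal F(H+\sqrt t\,V-E)\,dE .
\]
We change variables for $V=W$, apply \eqref{eq:gft}, and change variables back for $V=X$. Since $\mathcal F\ge0$, there is $\epsilon=o(1)$ with
\[
(1-\epsilon)\mathcal A_X((1-\epsilon)b)-\epsilon\le\mathcal A_W(b)\le(1+\epsilon)\mathcal A_X((1+\epsilon)b)+\epsilon .
\]

Theorem~\ref{thm:LSY} applies to $H+\sqrt t\,X$ with $g=\kappa t$, $G=n^{-1/4}$ and time $\varsigma^2t$. Indeed, the required bounds follow from \eqref{eq:ll} at $y=g$ and the Poisson formula. By \eqref{eq:ll} and Biane's formula \cite{Biane}, the density of the free convolution near $E_0$ is $\rho(E_0)+o(1)$. Hence the averaged joint moments of linear statistics of $\Hb$ are asymptotically those of the sine process of density $\rho(E_0)$. Part (ii) follows by inclusion--exclusion and by approximating $O$ with linear combinations of products.
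\end{proof}

\section{Local Hamiltonians}\label{sec:local}

We view \eqref{eq:local} as a Kronecker matrix with respect to the site $v$ from (\textbf{H2}). Thus $N=q$, $m=q^{|\mathcal V|-1}$ and $K_0=\sum_{e\not\ni v}a_eX_e$, and we condition on $K_0$. For $S\subset\mathcal V$ let $\tr_S$ be the normalized partial trace over $S\setminus\{v\}$, regarded as a projection on $\CC^{m\times m}$. Expanding each $X_e$ with $e\ni v$ in an orthonormal Hermitian basis on $e\setminus\{v\}$ gives the form \eqref{eq:kron} with
\[
\Gamma=\sum_{e\ni v}a_e^2\tr_e .
\]

Both conditions will be verified by propagating information from $v$ through the graph. Start with the union $S$ of all terms containing $v$. As long as $S\ne\mathcal V$, by (\textbf{H1}) we can choose a maximal nonempty set $T$ of the form $f\cap S$ with $f\in\mathcal E$, $f\not\subset S$. Let $\mathcal E_T$ be the set of these $f$ with $f\cap S=T$, and let $S'=\bigcup_{f\in\mathcal E_T}f\setminus S$. We then replace $S$ by $S\cup S'$. After finitely many stages we reach $\mathcal V$.

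At each stage expand $K_0=\sum_\alpha s_\alpha\otimes Z_\alpha$. Here $s_\alpha$ runs over tensor products, over the sites of $S\setminus\{v\}$, of Hermitian single-site bases that contain the identity and are orthonormal for the normalized trace. Let $\sum'$ denote the sum over the $(q^2-1)^{|T|}$ indices for which $s_\alpha$ differs from the identity exactly on $T$. Put
\[
\Phi[B]=\sum\nolimits'Z_\alpha BZ_\alpha,\qquad\mathcal L[B]=\tfrac12\sum\nolimits'[Z_\alpha,[Z_\alpha,B]] .
\]
If $B=\tr_SB$, orthogonality gives
\begin{equation}\label{eq:dom}
2\Tr B^*\mathcal L[B]\le\|[K_0,B]\|_2^2,\qquad\Phi[B]\le\tr_S[K_0BK_0]\quad\text{if }B\ge0 .
\end{equation}
The matrices $q^{|T|}Z_\alpha$ in $\sum'$ are i.i.d. By the maximality of $T$, each is the sum of a Gaussian scalar and of independent GUE matrices $a_fX_{f\setminus S}$, $f\in\mathcal E_T$. After truncation, the matrix Bernstein inequality \cite[Theorem 6.1.1]{Tropp} shows that w.o.p.
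\begin{equation}\label{eq:good}
\|\Phi[I]-c_q\|\le q^{-1/2},\qquad\Big\|\mathcal L-\sum_{f\in\mathcal E_T}a_f^2(1-\tr_{f\setminus S})\Big\|_{S_2\to S_2}\le q^{-1/2},
\end{equation}
where $c_q$ is a bounded scalar. From now on we assume \eqref{eq:good} at every stage, and $\|K_0\|\le C$.

\subsection{Bounds on $M$ (assumption (\textbf{M1}))}

\begin{lem}\label{lem:M1}
We have $\|M(z)\|\le1/a_{e_0}$. For every $\rho_*>0$ there is $c>0$ such that, for large $q$ and $0<\Im z\le1$, the bound $\la\Im M(z)\ra\ge\rho_*$ implies $\Im M(z)\ge c$.
\end{lem}

\begin{proof}
By (\textbf{H2}) and uniqueness, $M$ commutes with all unitaries on $e_0\setminus\{v\}$. Hence $\tr_{e_0}A=A$ and $J\ge a_{e_0}^2A$, so that
\begin{equation}\label{eq:MAM}
A\ge a_{e_0}^2M^*AM,\qquad A\ge a_{e_0}^2MAM^* .
\end{equation}
Testing these inequalities on a pair of top singular vectors of $M$ gives $\|M\|\le1/a_{e_0}$.

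Suppose the second claim fails along a sequence $q\to\infty$, $z=z_q$. Then $z$ is bounded, and so is $M^{-1}$. Call a bounded sequence $\varphi$ of positive functionals on $\CC^{m\times m}$ \emph{null} if $\varphi(A)\to0$. By assumption there is a null sequence of states. We show that at every stage $\varphi\circ\tr_S$ is null whenever $\varphi$ is. For $S=\mathcal V$ this gives $\la A\ra\to0$, a contradiction.

Let $\mathfrak A$ be the set of bounded sequences of matrices $Y$ such that $\varphi(Y^*\,\cdot\,Y)$ is null for every null $\varphi$. It is a unital algebra, closed under uniform limits. By \eqref{eq:MAM} it contains $M$ and $M^*$. By polynomial approximation it contains $M^{-1}=(M^*M)^{-1}M^*$. Since $J=(M^{-1})^*AM^{-1}$, every null $\varphi$ satisfies $\varphi(J)\to0$. Hence $\varphi\circ\tr_e$ is null for all $e\ni v$, which settles the initial set $S$.

Assume the claim for $S$. Let $\varphi=\varphi\circ\tr_S$ be null and put $A_S=\tr_SA$. Then $\varphi(Y^*A_SY)\to0$ for all $Y\in\mathfrak A$. The same holds for $Y=\tr_eM$ with $e\ni v$, because
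\[
(\tr_eM)^*A_S(\tr_eM)\le\tr_e[M^*A_SM].
\]
It therefore holds for $K_0=M^{-1}+z+\Gamma[M]$. By \eqref{eq:dom}, $\varphi\circ\Phi$ is null, and it is again invariant under $\tr_S$. So all $\varphi\circ\Phi^j$ are null.

The map $\mathcal L$ vanishes on the range of $\tr_{S'}$. By \eqref{eq:good}, its spectrum on the orthogonal complement lies within $q^{-1/2}$ of a fixed finite set of positive numbers. Hence there is a fixed polynomial $g$ with
\[
\|g(\mathcal L)-\tr_{S'}\|_{S_2\to S_2}\le q^{-|\mathcal V|}.
\]
This difference is then also $o(1)$ with respect to the operator norm on $\CC^{m\times m}$. In that sense $\mathcal L=c_q-\Phi+o(1)$ as well. It follows that
\[
\varphi(\tr_{S'}A)=\varphi\big(g(c_q-\Phi)[A]\big)+o(1)\to0,
\]
which is the claim for $S\cup S'$.
\end{proof}

\subsection{Stability (assumption (\textbf{M2}))}

\begin{lem}\label{lem:M2}
Let $z$ lie in a bounded subset of the closed upper half-plane, and let $M$ be a solution of \eqref{eq:MDE} satisfying \textup{(\textbf{M1})}. Then for large $q$ the inequalities in \textup{(\textbf{M2})} hold at $z$, with a constant independent of $q$ and $z$.
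\end{lem}

\begin{proof}
Suppose that along a sequence $\|B\|_2=1$ and $B\approx\cT_{ab}[B]$, where $\approx$ means equality up to $o(1)$ in $\|\cdot\|_2$. Put $Y=J^{-1}B$ and $Z=M_a^{-1}YM_b$. By \eqref{eq:contr}, $\sum_i\|ZK_i-K_iY\|_2^2\to0$. The part of this sum that belongs to a term $e\ni v$ equals
\[
a_e^2\big(\|Z-\tr_eZ\|_2^2+\|Y-\tr_eY\|_2^2+\|\tr_e(Z-Y)\|_2^2\big).
\]
Thus $Z\approx Y\approx\tr_eY$ for all $e\ni v$, and $M_aY\approx YM_b$.

If $a\ne b$, the imaginary part of $\Tr Y^*(M_aY-YM_b)$ is $\pm(\Tr Y^*AY+\Tr YAY^*)$. This forces $Y\approx0$, a contradiction.

If $a=b$, then $Y$ approximately commutes with $M_a$, with $M_a^{-1}$ and with each $\tr_eM_a$. By \eqref{eq:MDE}, $[K_0,Y]\approx0$. By \eqref{eq:dom} and \eqref{eq:good}, $Y\approx\tr_SY$ then implies $Y\approx\tr_{S\cup S'}Y$. Going through all stages we get $Y\approx\la Y\ra$, that is, $B\approx\la Y\ra J$. If $\la AB\ra=0$, this gives $B\approx0$, again a contradiction.
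\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
The expected eigenvalue distribution of $\Hb$ converges to a compactly supported law \cite{CC}. By Gaussian concentration and Lemma~\ref{lem:transfer}(i), for each fixed $z$ the number $\la M(z)\ra$ is w.o.p.\ within $o(1)$ of the Stieltjes transform of this law. By Lemmas~\ref{lem:M1} and \ref{lem:M2} and \eqref{eq:lip}, for each $\rho_*>0$ the function $\max(\la\Im M\ra,\rho_*)$ is Lipschitz on the strip $0<\Im z\le1$, uniformly for large $q$. Hence the limit law has a continuous density $\rho$, and $\la\Im M\ra$ converges uniformly on bounded parts of the strip.

Let $\rho(E_0)>0$. Then w.o.p.\ the matrix $K_0$ is such that (\textbf{M1})--(\textbf{M2}) hold on a fixed interval around $E_0$, with density of states $\rho+o(1)$. Theorem~\ref{thm:kron}(ii) shows that the average of $\mathcal C(O,E)$ over $|E-E_0|\le b$ converges to $\mathcal C_{\sin}(O)$.

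It remains to remove the average. The trace part of $a_{e_0}X_{e_0}$ is a Gaussian multiple of the identity, independent of the rest of $\Hb$. Its standard deviation is $a_{e_0}q^{-|e_0|}\ge a_{e_0}N^{1/4}b$. For $|x|\le b$, the law of $\Hb+x$ therefore has density $1+o(1)$ with respect to that of $\Hb$, outside an event of probability $O(n^{-D})$ for every $D$. Applying this to $O\ge0$ shows that $\mathcal C(O,E_0)$ has the same limit as the average.
\end{proof}

\end{document}
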